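\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cW}{\mathcal W}
\newcommand{\n}{\hat{\mathfrak n}}
\newcommand\ind{\operatorname{ind}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Fr{\operatorname{Fr}}
\newcommand\pr{\operatorname{pr}}
\newcommand\alt{\operatorname{alt}}

\title[A Casselman-Shalika formula in depth zero]
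{A Casselman-Shalika formula for all generic representations of depth zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a split $p$-adic group with connected centre we express the Whittaker
function of any generic representation of depth zero as a trace of Frobenius
on the coherent cohomology of a Springer fibre of the dual group.
The formula holds in families over $\overline\Z[1/p]$, for every $p$.
It comes from a twisted Satake isomorphism that matches double cosets with
an explicit basis of functions on tame Langlands parameters.
\end{abstract}

\maketitle

\section{Introduction}

The formula of Casselman and Shalika \cite{CS} reads off the Whittaker function
of an unramified representation from its Langlands parameter.
It has been extended to Iwahori-fixed vectors (\cite{L}, \cite{R}, \cite{MS},
\cite{FFG}) and, for $GL_n$, to the values of the newform on the torus
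(\cite{Ma}, \cite{Mi}). In this paper we prove such a formula for every
generic representation of depth zero, whatever its supercuspidal support.

Let $G$ be a split reductive group with connected centre, for example an
adjoint group, over a non-archimedean local field $F$ with residue field
$\F_q$ of characteristic $p$. Let $B=TN$ be a Borel subgroup, $K=G(\cO)$, and
$I_1\subset K$ the pro-$p$ Iwahori subgroup containing $N(\cO)$.
A non-degenerate character $\Psi$ of $N$ of conductor $1$ defines a character
$\psi$ of $I_1$. The Whittaker model of an irreducible generic representation
$\pi$ of depth zero contains a unique $(I_1,\psi)$-eigenfunction $\cW_\pi$ with
$\cW_\pi(1)=1$. It is supported on the sets $Nt_\lambda K$, where $\lambda$ is
a dominant coweight and $t_\lambda=\lambda(\varpi)$.

A {\sl tame parameter} is a pair $(\gamma,\sigma)$ of elements of the dual
group $\hat G$ with $\gamma\sigma\gamma^{-1}=\sigma^q$. The coweight $\lambda$
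determines a Levi subgroup $\hat L_\lambda$, a partial flag variety $X_\lambda$
of $\hat G$, and a line bundle $\cL_\lambda$ on it. If $\sigma=s$ is
semisimple, the fixed locus $X_\lambda^s$ is smooth and $\gamma$ acts on it.
Our main result is the following.

\begin{Thm}\label{intro:CS}
Let $\pi$ be an irreducible generic complex representation of depth zero, with
semisimple Langlands parameter $(\gamma,s)$. For $\lambda$ dominant and $x\in K$,
$$\cW_\pi(t_\lambda x)=\delta_B^{1/2}(t_\lambda)\sum_{i,j}(-1)^{i+j}q^i
\tr\left(f_{\lambda,x}\gamma\mid H^j(X_\lambda^s,\Omega^i\otimes\cL_\lambda)\right).$$
\end{Thm}

Here $f_{\lambda,x}$ is a class function on $\hat L_\lambda$. It is defined in
(\ref{fx}) in terms of the finite group $G(\F_q)$ and does not depend on $\pi$.
At a point of $X_\lambda^s$ it is evaluated on the image of $s$ in the Levi
quotient of the stabilizer. The parameter of $\pi$ is described in section
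\ref{sec:induced}.

For any class function $f$, the sum above extends to a regular function
$a_{\lambda,f}$ on the scheme of tame parameters over $A=\overline\Z[1/p]$.
For instance, for $GL_n$ and $\lambda=(1,0,\dots,0)$ the functions
$\tr(\gamma\sigma^j)$ are of this form. The formula holds over every
$A$-algebra (Theorem \ref{CS1}). In particular it constructs from their
parameters all generic representations of depth zero in any characteristic
$\ell\ne p$.

We also prove a second formula, for the $K$-type that takes the place of the
spherical vector (Theorem \ref{CS2}). There the values are traces of $\gamma$
on irreducible representations of the centralizer of $s$. For $s=1$ it is the
formula of \cite{CS}.

As in \cite{FGKV} and Gurevich's paper \cite{G} (see also \cite{GK},
\cite{Luo}), the formula is deduced from a matching of two bases.
Let $H=\End_G(\ind_{I_1}^G\psi)$, and let $\cR$ be the ring of invariant
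functions on tame parameters, both over $A$. The part of $H$ supported on
$Kt_\lambda K$ consists of explicit operators $T_{\lambda,f}$, where $f$ runs
over a quotient $\cB_\lambda$ of the ring of class functions on $\hat L_\lambda$.

\begin{Thm}\label{intro:Satake}
Every element of $\cR$ is uniquely a finite sum $\sum_\lambda a_{\lambda,f_\lambda}$
with $f_\lambda\in\cB_\lambda$. The map $T_{\lambda,f}\mapsto a_{\lambda,f}$ is
an isomorphism of algebras $H\simeq\cR$.
\end{Thm}

The existence of an isomorphism $H\simeq\cR$ is predicted in \cite{DHKM2}; see
\cite{HM} for $GL_n$ and \cite{Z} for $\overline\Q_\ell$-coefficients.
Its existence alone does not compute Whittaker functions. The point of Theorem
\ref{intro:Satake} is the matching of bases, which to our knowledge is new
even for $GL_n$.

The proof follows Casselman's method. The eigenvalue of $T_{\lambda,f}$ on an
induced representation is a sum of exponentials whose coefficients come from
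intertwining operators. We compute these coefficients using Shahidi's local
factors \cite{Sh}, and recognize the sum as an Atiyah-Bott fixed point formula.
The case $\lambda=0$ is a theorem of Li and Shotton \cite{LS} when the bad
primes are inverted, and we remove that hypothesis.
Positive depth and non-split groups are not treated.

\section{Notations}

Let $\cO$ be the ring of integers of $F$ and $\varpi$ a uniformizer. We regard
$A$ as a subring of $\C$. The group $G$ is split over $\cO$ and its centre is a
torus. Levi and parabolic subgroups always contain $T$. Every Levi subgroup $L$
again has connected centre, so $\hat L$ has simply connected derived group.
Sans serif letters denote $\F_q$-points, and $K_1$ is the kernel of
$K\to\mathsf G$. For a pro-$p$ group $J$ we write $e_J$ for the averaging
idempotent. The character $\Psi$ is non-trivial on the $\cO$-points of each
simple root group and trivial on $N\cap K_1$.

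Let $\Phi$ be the set of roots, $W$ the Weyl group, $\Lambda=X_*(T)=X^*(\hat T)$,
and $\Lambda^+$ the set of dominant coweights. Fix a $W$-invariant Euclidean
norm on $\Lambda$. For a Levi subgroup $M$ let $\Lambda_M=X^*(\hat M)$ be the
lattice of central coweights of $M$.

For $\mu\in\Lambda$ let $P_\mu=L_\mu N_\mu$ be the parabolic subgroup whose
roots satisfy $\alpha(\mu)\ge0$. For a parabolic subgroup $Q$ let $\bar Q$ be
its opposite, $i_Q$ normalized induction, and $\n_Q$ the nilradical of the Lie
algebra of the dual parabolic. Put $\n_\mu=\n_{P_\mu}$.

For $s\in\hat T(\C)$ let $\Phi_s=\{\alpha:\alpha^\vee(s)=1\}$. The centralizer
$\hat G_s$ is connected, and the stabilizer $W_s$ is the Weyl group of $\Phi_s$.

A smooth $A[G]$-module has {\sl depth zero} if it is generated by vectors fixed
by pro-$p$ radicals $G_x^+$ of parahoric subgroups. Such modules form a direct
factor of the category of smooth modules \cite[Appendice]{D}.

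\section{Functions on parameters}

Let $Z_L$ be the $A$-scheme of tame parameters in $\hat L$, so that
$\cR=\cO(Z_G)^{\hat G}$. It is flat with reduced complex fibre \cite{DHKM1}, so
functions on it are determined by their complex values. Put
$$\cB_L=A[\Lambda]^{W_L}\big/\big(f(t^q)-f(t):f\in A[\Lambda]^{W_L}\big).$$
This is a free $A$-module, and $\cB_L\otimes\C$ is the algebra of functions on
the finite set $S_L$ of $W_L$-orbits in $\hat T(\C)$ stable under
$t\mapsto t^q$; see \cite[Thm.~3.13]{Li} and \cite[\S1]{LS}. Each $f\in\cB_L$
gives an invariant function $f(\sigma)$ on $Z_L$. We write
$\cB_\mu=\cB_{L_\mu}$. For $f\in\cB_\lambda$ and $\mu=x\lambda$ with $x\in W$
we put $f_\mu=x(f)\in\cB_\mu$.

\subsection{Cuspidal pairs}
A {\sl cuspidal pair} $(M,s)$ consists of a Levi subgroup and an element
$s\in\hat T(\C)$ such that $\Phi_s\cap\Phi_M=\emptyset$ and some $w\in W_M$,
necessarily unique, satisfies $w(s)=s^q$ and $\Lambda^w=\Lambda_M$.
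There are finitely many cuspidal pairs.

Every $\gamma$ in the coset $\hat Tw$ gives a parameter $(\gamma,s)$. Since
$(1-w)\hat T=\hat T\cap\hat M_{der}$, the $\hat T$-conjugacy classes in this
coset correspond bijectively to the characters $\mu\mapsto\mu(\gamma)$ of
$\Lambda_M$. Thus $r\in\cR$ restricts to a Laurent polynomial
$$r(\gamma,s)=\sum_{\mu\in\Lambda_M}r_\mu(M,s)\,\mu(\gamma).$$

\begin{Lem}\label{closed}
Every class in $S_G$, and every closed orbit in $Z_G(\C)$, comes from a cuspidal
pair. In particular the coefficients $r_\mu(M,s)$ determine $r$.
\end{Lem}

\begin{proof}
Given $s\in S_G$, choose $w$ with $w(s)=s^q$ preserving a positive system of
$\Phi_s$. Let $M$ be the Levi subgroup whose roots vanish on $\Lambda^w$. Then
$w\in W_M$ and $\Lambda_M=\Lambda^w$. The sum of the positive coroots of
$\Phi_s$ lies in $\Lambda^w$, so $\Phi_s\cap\Phi_M=\emptyset$.

If the orbit of $(\gamma,\sigma)$ is closed, the closure of the group generated
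by $\gamma,\sigma$ is reductive. It is also solvable, so $\gamma$ and $\sigma$
are semisimple. The element $\gamma$ normalizes the centralizer of $\sigma$,
hence a Borel pair in it. After conjugation $\sigma\in\hat T$ and
$\gamma\in\hat Tw$, with $w$ as above.
\end{proof}

\subsection{The functions $a_{\lambda,f}$}
Let $X_\lambda=\hat G/\hat P_{-\lambda}$, and let $\cL_\lambda$ be the
equivariant line bundle whose fibre at the base point is the character
$\lambda$. The scheme
$$Y=\{(g,x)\in\hat G\times X_\lambda:gx=x\}$$
is smooth over $\Z$ and projective over the regular scheme $\hat G$. Hence
$R\Gamma(Y,\cL_\lambda)$ is a perfect complex of $\cO(\hat G)$-modules. An
element $f\in A[\Lambda]^{W_{L_\lambda}}$ is a class function on
$\hat L_\lambda$, and so defines a function on $Y_A$.

Let $(\gamma,\sigma)$ be a tame parameter over an $A$-algebra $C$. The
endomorphism
$$\Theta(g,x)=(\gamma^{-1}g^q\gamma,\ \gamma^{-1}x)$$
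of $Y_C$ covers an endomorphism of $\hat G_C$ that fixes $\sigma$, and $\gamma$
identifies $\Theta^*\cL_\lambda$ with $\cL_\lambda$. Therefore $f\cdot\Theta^*$
acts on the derived fibre of $R\Gamma(Y,\cL_\lambda)$ at $\sigma$, which is a
perfect complex of $C$-modules. Define $a_{\lambda,f}(\gamma,\sigma)\in C$ to be
its trace. This is functorial in $C$ and invariant under conjugation, so
$a_{\lambda,f}\in\cR$. The same geometry underlies the coherent Springer sheaf;
see \cite{Z}.

\begin{Prop}\label{lefschetz}
For a complex parameter $(\gamma,s)$ with $s$ semisimple,
\begin{equation}\label{hodge}
a_{\lambda,f}(\gamma,s)=\sum_{i,j}(-1)^{i+j}q^i
\tr\left(f\gamma\mid H^j(X_\lambda^s,\Omega^i\otimes\cL_\lambda)\right).
\end{equation}
For a cuspidal pair $(M,s)$, as rational functions of $\gamma\in\hat Tw$,
\begin{equation}\label{fixed}
a_{\lambda,f}(\gamma,s)=\sum_{\mu\in W\lambda\cap\Lambda_M}
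f_\mu(s)\,\mu(\gamma)\,
\frac{\det(1-q\gamma\mid\n_{-\mu}^s)}{\det(1-\gamma\mid\n_{-\mu}^s)}.
\end{equation}
In particular $a_{\lambda,f}$ depends only on the image of $f$ in $\cB_\lambda$.
\end{Prop}

\begin{proof}
The fibre of $Y\to\hat G$ over $s$ is the smooth scheme $X_\lambda^s$. Hence the
homology sheaves of the derived fibre are the exterior powers of the dual of
the cokernel of the differential of $Y\to\hat G$. At $x$ this cokernel is
$T_xX_\lambda/(s-1)T_xX_\lambda=T_xX_\lambda^s$. The differential of
$g\mapsto g^q$ at $s$ is $1+s+\dots+s^{q-1}$, which acts on coinvariants by $q$.
So $\Theta^*$ acts on the $i$-th homology sheaf $\Omega^i$ by $q^i\gamma$.
This proves (\ref{hodge}).

For (\ref{fixed}) we may assume that the closed group generated by $\gamma$
contains $Z(\hat M)^\circ$, since such $\gamma$ are dense. The stabilizer of a
point fixed by $\gamma$ and $s$ then meets $\hat M$ in a parabolic subgroup.
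This subgroup contains $\hat T$, because $s$ is regular in $\hat M$, and then
it equals $\hat M$, because $\Lambda^w=\Lambda_M$. Thus the fixed points of
$\gamma$ on $X_\lambda^s$ are the $\hat M$-fixed points of $X_\lambda$, which
are indexed by $W\lambda\cap\Lambda_M$. At the point $\mu$ the cotangent space
is $\n_{-\mu}^s$, the fibre of $\cL_\lambda$ is $\mu$, and $f$ takes the value
$f_\mu(s)$. Now apply the Atiyah-Bott formula.
\end{proof}

\subsection{The spectral basis}

\begin{Lem}\label{saturated}
If $f\in\cB_L\otimes\C$ and $f(\sigma)\in\cO(Z_L)$, then $f\in\cB_L$.
\end{Lem}

\begin{proof}
Work over $\Z[1/p]$, where all the schemes are defined. Let
$\mathfrak c=\hat T/W_L$. By Steinberg \cite{St}, applied on geometric fibres,
the map $\hat L^{reg}\to\mathfrak c$ is smooth and surjective and its fibres are
conjugacy classes. The map
$$\hat L\times\hat L^{reg}\to\hat L^{reg}\times_{\mathfrak c}\hat L^{reg},
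\qquad(g,\sigma)\mapsto(\sigma,g\sigma g^{-1})$$
is a surjection of smooth schemes with fibres of constant dimension. So it is
faithfully flat.

Let $\sigma=su$ be a regular geometric point lying over $\Spec\cB_L$. Then $s^q$
is conjugate to $s$, so it has the same centralizer. Also $u^q$ generates the
same closed group as $u$. Hence $\sigma^q$ is regular. Pulling back along
$\sigma\mapsto(\sigma,\sigma^q)$, we see that the open part of $Z_L$ where
$\sigma$ is regular is faithfully flat over $\Spec\cB_L$. Therefore
$\cB_L\to\cO(Z_L)$ stays injective after tensoring with $\C/A$.
\end{proof}

\begin{Prop}\label{basis}
The map $\bigoplus_{\lambda\in\Lambda^+}\cB_\lambda\to\cR$,
$(f_\lambda)\mapsto\sum a_{\lambda,f_\lambda}$, is bijective.
\end{Prop}

\begin{proof}
Let $\gamma$ tend to infinity in a general direction. All the fractions in
(\ref{fixed}) stay bounded, so the exponents of the Laurent polynomial
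$a_{\lambda,f}(\gamma,s)$ lie in the convex hull of $W\lambda\cap\Lambda_M$.
In directions close to $\mu$ the fraction indexed by $\mu$ tends to $1$. Hence
\begin{equation}\label{leading}
a_{\lambda,f}(\gamma,s)=\sum_{\mu\in W\lambda\cap\Lambda_M}f_\mu(s)\mu(\gamma)
+\big(\text{terms }\nu(\gamma)\text{ with }|\nu|<|\lambda|\big).
\end{equation}
Suppose $\sum a_{\lambda,f_\lambda}=0$ and take $\lambda$ of maximal norm with
$f_\lambda\ne0$. Then $f_\lambda(s)=0$ for all cuspidal pairs of $L_\lambda$.
This contradicts Lemma \ref{closed} for $L_\lambda$, so the map is injective.

Let $0\ne r\in\cR$. The set of $\mu$ for which some $r_\mu(M,s)$ is non-zero is
finite and $W$-stable. Choose a dominant $\lambda$ of maximal norm in it, and
put $L=L_\lambda$. The torus $Z(\hat L)^\circ$ acts on $Z_L$ by translating
$\gamma$. Let $r'\in\cO(Z_L)$ be the component of $r|_{Z_L}$ on which it acts by
$\lambda$. The exponents $\mu$ of $r'$ differ from $\lambda$ by rational
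combinations of coroots of $L$, and these are orthogonal to $\lambda$. By
maximality, $\mu=\lambda$.

So $r'/\lambda(\gamma)$ takes only the finitely many values $r_\lambda(M,s)$,
$M\subset L$. For fixed $s$ the possible $\gamma$ form a coset of the connected
group $\hat L_s$. Hence $r'/\lambda(\gamma)=f(\sigma)$ for a function $f$ on
$S_L$, and $f\in\cB_\lambda$ by Lemma \ref{saturated}. By (\ref{leading}),
passing from $r$ to $r-a_{\lambda,f}$ removes the exponents $W\lambda$ and adds
only exponents of smaller norm. After finitely many steps we reach $0$.
\end{proof}

\section{Hecke algebras}

\subsection{The finite Hecke algebra}\label{sec:finite}
Let $\Gamma=\ind_{\mathsf N}^{\mathsf G}\psi$ be the Gelfand-Graev module over
$A$, with its standard generator $y_0$. Define $\Gamma_L$ likewise. Fix an
isomorphism $\overline\F_q^\times\simeq(\Q/\Z)_{p'}$. Deligne-Lusztig theory then
attaches to every irreducible complex representation of $\mathsf L$ a class in
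$S_L$, compatibly with parabolic induction. We need the following facts. For
the first two see \cite[\S10]{DL} and \cite[Ch.~8]{C}, and for the third
\cite{HL}.

\begin{enumerate}
\item $\Gamma_L\otimes\C=\bigoplus_{s\in S_L}\kappa_s^L$, where $\kappa^L_s$ is
irreducible of class $s$. For $\lambda$ dominant,
$\Gamma^{\mathsf N_{-\lambda}}\simeq\Gamma_{L_\lambda}$ with generator
$e_{\mathsf N_{-\lambda}}y_0$. For a cuspidal pair, $\kappa_s^M$ is cuspidal and
$\kappa_s=\kappa_s^G$ occurs once in its parabolic induction.

\item The Alvis-Curtis dual $\kappa'_s$ of $\kappa_s$ also occurs once there. For
$M\subset L$, the representations $\kappa_s$ and $\kappa'_s$ lie in the inductions
of their analogues for $L$. One has $\dim\kappa_s=q^{|\Phi_s|/2}\dim\kappa'_s$,
and $\kappa'_s=\kappa_s$ if $\Phi_s=\emptyset$.

\item For any $A[\mathsf G]$-module $V$ the map
$e_{\mathsf N_{-\mu}}:V^{\mathsf N_\mu}\to V^{\mathsf N_{-\mu}}$ is bijective.
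\end{enumerate}

We write $\pr_\mu$ for the projection onto $V^{\mathsf N_\mu}$ along the kernel
of $e_{\mathsf N_{-\mu}}$. It is functorial in $V$ and commutes with
$\mathsf L_\mu$. For $f\in\cB_L$ let $z_f$ be the central element of
$\C[\mathsf L]$ that acts by $f(s)$ on representations of class $s$.

\begin{Prop}\label{finite}
One has $z_f\in A[\mathsf L]$, and $f\mapsto z_f$ is an isomorphism
$\cB_L\simeq\End_{\mathsf L}(\Gamma_L)$.
\end{Prop}

\begin{proof}
We follow \cite{LS}, except for the integrality of (\ref{green}).
The lattice $\cB_L$ is self-dual for the trace
$f\mapsto\sum_sf(s)\dim\kappa^L_s/\operatorname{rank}\Gamma_L$
\cite[Prop.~2.2]{Li}, and this trace is integral on $\End_{\mathsf L}(\Gamma_L)$.
So the first assertion implies the second.

We may assume that $f=\sum m(\mu)e^\mu$ with $m(\mu)\in\Z$. Let $g=zu$ be a
Jordan decomposition in $\mathsf L$. Let $W'$ and $Q_w$ be the Weyl group and the
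Green functions of the connected centralizer of $z$. Identify the coweights of a
rational maximal torus of this centralizer with $\Lambda$. Its Frobenius $\Fr$
acts on $\Lambda$ by $q$ times an element of $W_L$, and $z^{-1}$ corresponds to
a coset $\Xi\in(\Lambda\otimes\Q)/\Lambda$ fixed by $W'$ and $\Fr$.
Expand the regular character in Deligne-Lusztig characters and use their
character formula, as in \cite[\S\S6--7]{LS}. The coefficient of $g^{-1}$ in
$z_f$ is then, up to a sign and a power of $p$,
\begin{equation}\label{green}
\frac1{|W'|}\sum_{w\in W'}\operatorname{sgn}(w)Q_w(u)
\sum_{\nu\in\Xi}m(w\Fr\nu-\nu).
\end{equation}
The inner sum is the coefficient of $z^{-1}$ in the image of $f$ in the group
ring of $T_w(\F_q)=\Lambda/(w\Fr-1)\Lambda$.

Fix $\ell\ne p$. The number $Q_w(u)$ is the alternating trace of $w\Fr$ on the
$\ell$-adic cohomology of the Springer fibre of $u$ (\cite{Lu}, and
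\cite[Thm.~5.5]{Sho} for all $q$). So it suffices to prove that (\ref{green}) is
$\ell$-integral with $\operatorname{sgn}(w)Q_w(u)$ replaced by $\tr(w\Fr\mid E)$,
where $E$ is an $\ell$-adic lattice with an action of
$W'\rtimes\langle\Fr\rangle$. The $W'$-orbit of $\nu$ then contributes the
trace of
$$\frac1{|W'_\nu|}\sum_{w\in W'}m(w\Fr\nu-\nu)\,w\Fr,$$
where $W'_\nu$ is the stabilizer. The coefficient of $w$ is left invariant under
$W'_\nu$ and right invariant under $W'_{\Fr\nu}$, a group of the same order.
Hence this operator maps $E\otimes\Q$ into $E^{W'_\nu}\otimes\Q$ and preserves
the lattice $E^{W'_\nu}$. Its trace is therefore integral.
\end{proof}

For $\lambda\in\Lambda^+$ let $\psi_\lambda(n)=\Psi(t_\lambda nt_\lambda^{-1})$,
a character of $\mathsf N$, and let $e_\lambda$ be its idempotent. By (1), (3)
and the proposition, $e_\lambda\Gamma$ is a free $\cB_\lambda$-module generated
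by $\pr_\lambda y_0$. For $x\in K$ we define $f_{\lambda,x}\in\cB_\lambda$ by
\begin{equation}\label{fx}
e_\lambda\,x\,y_0=z_{f_{\lambda,x}}\pr_\lambda y_0.
\end{equation}

\subsection{The algebra $H$}
The algebra $H=\End_G(\ind_K^G\Gamma)$ acts on
$\Hom_K(\Gamma,V)=V^{I_1,\psi}$ for every smooth module $V$. For
$\lambda\in\Lambda^+$ put $K^\lambda=K\cap t_\lambda Kt_\lambda^{-1}$.

By Frobenius reciprocity, the part of $H$ supported on $Kt_\lambda K$ is the
space of $b\in\End_A(\Gamma)$ with $bk=(t_\lambda^{-1}kt_\lambda)b$ for all
$k\in K^\lambda$. This condition says that $b$ commutes with $\mathsf L_\lambda$
and $b=e_{\mathsf N_\lambda}b\,e_{\mathsf N_{-\lambda}}$; compare \cite{He}. By
Proposition \ref{finite}, $b=z_f\pr_\lambda$ for a unique $f\in\cB_\lambda$.
Thus $H=\bigoplus_\lambda\{T_{\lambda,f}:f\in\cB_\lambda\}$, where for
$u\in\Hom_K(\Gamma,V)$
\begin{equation}\label{T}
(T_{\lambda,f}u)(y)=\delta_B^{1/2}(t_\lambda)\sum_{k\in K/K^\lambda}
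k\,t_\lambda\,u(z_f\pr_\lambda k^{-1}y).
\end{equation}

For $\mu\in W\lambda$ put $U_\mu=\delta_B^{-1/2}(t_\lambda)e_{K_1}t_\mu e_{K_1}$.
The image of $K^\lambda$ in $\mathsf G$ is $\mathsf P_{-\lambda}$, and
$[K_1K^\lambda:K^\lambda]=\delta_B^{-1}(t_\lambda)q^{-\dim N_\lambda}$. Hence
$T_{\lambda,f}u$ is the composition of $u$ with
\begin{equation}\label{TU}
q^{-\dim N_\lambda}\sum_{k\in\mathsf G/\mathsf P_{-\lambda}}
k\,U_\lambda\,z_f\pr_\lambda k^{-1}.
\end{equation}

\subsection{Induced representations}\label{sec:induced}
Let $(M,s)$ be a cuspidal pair and $\gamma\in\hat Tw$. Extend $\kappa_s^M$ to
$Z(M)M(\cO)$ by letting $t_\mu$, $\mu\in\Lambda_M$, act by $\mu(\gamma)$.
Compact induction gives an irreducible supercuspidal representation
$\tau=\tau(\gamma,s)$ of $M$. For a parabolic subgroup $Q$ with Levi factor $M$,
the $\mathsf G$-module
$$V_Q=(i_Q\tau)^{K_1}=\Ind_{\mathsf Q}^{\mathsf G}\kappa_s^M$$
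does not depend on $\gamma$, and $\Hom_K(\Gamma,i_Q\tau)$ is a line.

Every irreducible complex representation $\pi$ containing a constituent of
$\Gamma$ is a subquotient of some $i_Q\tau(\gamma,s)$ \cite[\S6]{MP}. Its
semisimple Langlands parameter is $(\gamma,s)$. This is the only choice
compatible with parabolic induction, central characters and Deligne-Lusztig
theory; compare \cite{DR}.

\section{The Whittaker space $\left(\ind_N^G\Psi\right)^{I_1,\psi}$}

Let $\phi_0\in\ind_N^G\Psi$ be the $K_1$-invariant function supported on $NK_1$
with $\phi_0(1)=1$. The twisted Satake map
$$S_\Psi:\ind_K^G\Gamma=A[G]\otimes_K\Gamma\to\ind_N^G\Psi$$
is the $G$-map sending $1\otimes y_0$ to $\phi_0$. On functions it is
integration over $N$ against $\Psi^{-1}$. The next statement is known (compare
\cite{DR}, \cite{DHKM2}, \cite{Z}); we include a proof because we need the
supports.

\begin{Prop}\label{GG}
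The map $S_\Psi$ is an isomorphism onto the depth-zero part of $\ind_N^G\Psi$.
For $\lambda\in\Lambda^+$ it sends the $K_1$-fixed vectors of
$Kt_\lambda^{-1}\otimes\Gamma$ onto the $K_1$-fixed functions supported on
$Nt_\lambda K$. For every module $V$ of depth zero the map
$V^{I_1,\psi}\to V_{N,\Psi}$ is bijective.
\end{Prop}

\begin{proof}
The building is the union of the $N$-translates of the apartment of $T$. So the
depth-zero part is generated by the $G_x^+$-invariant functions $\phi_x$
supported on $NG_x^+$, where $x$ lies in this apartment and $\Psi$ is trivial on
$N\cap G_x^+$. The last condition means that $\alpha(x)\le0$ for all simple
$\alpha$. Then $N\cap G_x^+\subset K_1$ and
$\bar B\cap G_x^+\supset\bar B\cap K_1$. Hence $e_{G_x^+}\phi_0$ is $\phi_x$
times a power of $p$. This proves surjectivity.

By \ref{sec:finite}(1), the $K_1$-fixed part of $Kt_\lambda^{-1}\otimes\Gamma$
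is generated under $K$ by $e_{K_1}t_\lambda^{-1}\otimes y_0$. This vector
transforms under $\mathsf N$ by $\psi_\lambda$, so that part is a quotient of
$\ind_{\mathsf N}^{\mathsf G}\psi_\lambda$. Apply the previous paragraph with
$G_x^+=t_\lambda K_1t_\lambda^{-1}$. It shows that the image of our vector
generates the $K_1$-fixed functions on $Nt_\lambda K$, which form a copy of
$\ind_{\mathsf N}^{\mathsf G}\psi_\lambda$. So $S_\Psi$ is injective on
$K_1$-fixed vectors. Over $\C$ its kernel is generated by such vectors
\cite[Cor.~3.9]{BD}, so the kernel is zero.

For the last assertion, apply the first to $\Psi^{-1}$, tensor with $V$, and
take $G$-coinvariants.
\end{proof}

We can now state the precise form of Theorem \ref{intro:Satake}.

\begin{Thm}\label{main}
The operator $T_{\lambda,f}$ acts on $\Hom_K(\Gamma,i_Q\tau(\gamma,s))$ by
$a_{\lambda,f}(\gamma,s)$. The map $T_{\lambda,f}\mapsto a_{\lambda,f}$ is an
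isomorphism of $A$-algebras $H\simeq\cR$.
\end{Thm}

\begin{Cor}
The Whittaker space $(\ind_N^G\Psi)^{I_1,\psi}$ is a free $\cR$-module generated
by $\phi_0$. Its elements supported on $Nt_{-w_0\lambda}K$ are exactly the
functions $a_{\lambda,f}\cdot\phi_0$, $f\in\cB_\lambda$.
\end{Cor}

\begin{proof}
Combine the theorem with Proposition \ref{GG} and the equality
$Kt_\lambda K=Kt_{-w_0\lambda}^{-1}K$, where $w_0$ is the longest element of $W$.
\end{proof}

The theorem rests on two lemmas. One diagonalizes $U_\lambda$ by means of
intertwining operators, and the other computes these operators.

\subsection{The operator $U_\lambda$}
Fix $(M,s)$. Let $J_{Q'|Q}:i_Q\tau\to i_{Q'}\tau$ be the standard intertwining
operator, with measures giving the $\cO$-points volume $1$. It is rational in
$\gamma$ \cite[IV.1]{W}. Let $J^0_{Q'|Q}:V_Q\to V_{Q'}$ be the same integral
taken over the $\cO$-points only. It is independent of $\gamma$, and it is
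invertible \cite{HL}. Define scalars $c,c'$ by
$$J_{Q'|Q}=c(Q'|Q)J^0_{Q'|Q}\ \text{ on }\kappa_s,\qquad
J_{Q'|Q}=c'(Q'|Q)J^0_{Q'|Q}\ \text{ on }\kappa'_s.$$

For $\mu\in W\lambda\cap\Lambda_M$ choose $x_\mu\in K$ normalizing $T$ with
$x_\mu\mu=\lambda$, and put $Q_\mu^\pm=(Q\cap L_\mu)N_{\pm\mu}$. We regard
$i_{Q_\mu^\pm}\tau$ as induced from the representation
$\tau_\mu=i_{Q\cap L_\mu}\tau$ of $L_\mu$. Let
$E_\mu:V_{Q_\mu^+}\to V_{Q_\mu^-}$ send $v$ to the function supported on
$P_{-\mu}K_1$ whose value at $1$ is $q^{\dim N_\mu}v(1)$.

\begin{Lem}\label{spectral}
For $\gamma$ in general position one has, on $V_Q$,
$$U_\lambda=\sum_{\mu\in W\lambda\cap\Lambda_M}\mu(\gamma)\;
x_\mu\,J_{Q_\mu^-|Q}^{-1}\,E_\mu J_{Q_\mu^+|Q_\mu^-}\,J_{Q_\mu^-|Q}\,x_\mu^{-1}.$$
\end{Lem}

\begin{proof}
By Jacquet's lemma, $V_Q$ maps onto the $(K_1\cap L_\lambda)$-fixed part of the
normalized Jacquet module along $N_\lambda$, and this map carries $U_\lambda$ to
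$t_\lambda$. By the geometric lemma the Jacquet module is glued from conjugates
of the $\tau_\mu$, on which $t_\lambda$ acts by the distinct scalars
$\mu(\gamma)$. By the Mackey formula for $\mathsf G$, its fixed part has the same
dimension as $V_Q^{\mathsf N_\lambda}$. Since
$U_\lambda=U_\lambda e_{\mathsf N_\lambda}$, the rank of $U_\lambda$ is at most
this dimension. Hence $U_\lambda$ is semisimple, and its non-zero eigenvalues
are the $\mu(\gamma)$, with multiplicities $\dim\tau_\mu^{K_1\cap L_\mu}$.

Since $U_\lambda=x_\mu U_\mu x_\mu^{-1}$, it remains to show that on $V_{Q_\mu^-}$
the spectral projector of $U_\mu$ for the eigenvalue $\mu(\gamma)$ is
$E_\mu J_{Q_\mu^+|Q_\mu^-}$. The Iwahori factorization of $K_1$ gives, for $n\ge1$,
$$(U_\mu^nv)(1)=q^{\dim N_\mu}\mu(\gamma)^n
\int_{t_\mu^{-n}(N_\mu\cap K_1)t_\mu^n}v(x)\,dx.$$
The operator $U_\mu$ preserves the functions supported on $P_{-\mu}K_1$, and by
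this formula it multiplies them by $\mu(\gamma)$. By dimension they form the
whole eigenspace.

By rationality we may assume that $\gamma$ is far out in a direction close to
$\mu$. Then $\mu(\gamma)$ is strictly the largest eigenvalue in absolute value,
and the intertwining integral converges. The projector is
$\lim\mu(\gamma)^{-n}U_\mu^n$, and the formula computes its value at $1$.
\end{proof}

\subsection{The intertwining operators}

\begin{Lem}\label{cfun}
Put $\n=\n_Q\cap\n_{\bar Q'}$. Then
$$c(Q'|Q)=\frac{\det(1-q\gamma\mid\n^s)}{\det(1-\gamma\mid\n^s)},\qquad
c'(Q'|Q)=\frac{\det(1-q^{-1}\gamma\mid\n^s)}{\det(1-\gamma\mid\n^s)}.$$
\end{Lem}

\begin{proof}
Both $J$ and $J^0$ factor along a minimal gallery into operators induced from
Levi subgroups in which $M$ is maximal. By \ref{sec:finite}(2) we may therefore
assume that $Q$ is the maximal standard parabolic attached to a simple root
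$\alpha_0$, and $Q'=\bar Q$.

Call the coefficient of $\alpha_0^\vee$ in a coroot its {\sl level}. Write
$\n=\bigoplus_{i\ge1}\n_i$ accordingly, and let $r_i$ be the representation of
$\hat M$ on $\n_i$. Take $\tau$ unitary, and let $\tau_z$ be its twist by the
$z$-th power of the absolute value of the fundamental weight. Its parameter
$\gamma_z$ acts on $\n_i$ by $y^i\gamma$, where $y=q^{-z}$. Twisting by
unramified characters of $G$ changes nothing, so it suffices to treat the
$\tau_z$.

By Harish-Chandra (see \cite[IV.1]{W}), the poles of $J_{\bar Q|Q}$ are simple,
and they occur only where $\tau_z$ is fixed by a non-trivial element of
$N_G(M)/M$. In particular they lie on $\operatorname{Re}z=0$. By dominated
convergence, $c$ and $c'$ tend to $1$ as $\operatorname{Re}z\to\infty$.
Until Step 5 we assume that $F$ has characteristic $0$.

\smallskip
{\sl Step 1: the shape of $c$.}
We use the following results of Shahidi \cite[Thm.~3.5, Props.~7.3, 7.8]{Sh}.
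The representations $r_i$ are labelled so that unramified data have their usual
$L$-factors.
\begin{enumerate}
\item[(a)] $L(z,\tau,r_i)^{-1}=\prod_{u\in\Sigma_i}(1-uq^{-z})$, where
$\Sigma_i$ is a finite multiset of numbers of absolute value $1$.
\item[(b)] Up to monomials, the gamma factor of $(\tau,r_i)$ is
$\prod_{u\in\Sigma_i}(1-uq^{-z})/(1-uq^{1-z})$, and the local coefficient is the
product over $i$ of these factors evaluated at $iz$.
\end{enumerate}
Moreover $\tau$ is a component of a generic cusp form unramified at all other
finite places \cite[Prop.~5.1]{Sh}, and at all other places the gamma factors are
Artin factors. The global functional equation then shows that $\Sigma_i$ depends
only on $(M,\tau,r_i)$, and not on the ambient group.

The Jacquet functional on $i_Q\tau_z$ is polynomial in $y^{\pm1}$ and never zero
\cite{CS}. By Proposition \ref{GG} it never vanishes on the $(I_1,\psi)$-line, so
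its value there is a monomial. The same holds on the target of the intertwining
operator. Hence $c$ is a monomial divided by the local coefficient. Its limit at
$y=0$ fixes the monomial:
\begin{equation}\label{shape}
c=\prod_i\prod_{u\in\Sigma_i}\frac{1-quy^i}{1-uy^i}.
\end{equation}

\smallskip
{\sl Step 2: the function $c'$ and the degree.}
We deduce from (\ref{shape}) that
\begin{equation}\label{degree}
c'=\prod_i\prod_{u\in\Sigma_i}\frac{1-q^{-1}uy^i}{1-uy^i},\qquad
\sum_i|\Sigma_i|=\dim\n^s.
\end{equation}
If $\Phi_s=\emptyset$, no non-trivial element of $N_G(M)/M$ fixes $\kappa_s^M$.
Then there are no poles, and $c'=c=1$.

Otherwise $V_Q=\kappa_s\oplus\kappa'_s$, since $\End(V_Q)$ has dimension at most
$2$. The endomorphism supported on the non-trivial double coset has trace zero,
and its square is proportional to $J^0_{Q|\bar Q}J^0_{\bar Q|Q}$. So the
eigenvalues $j,j'$ of the latter on $\kappa_s,\kappa'_s$ satisfy
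$$j/j'=(\dim\kappa'_s/\dim\kappa_s)^2=q^{-2\dim\n^s}.$$
Write $\bar c=c(Q|\bar Q)$ and $\bar c'=c'(Q|\bar Q)$. On $\operatorname{Re}z=0$
these are the complex conjugates of $c$ and $c'$, by adjointness. Since
$J_{Q|\bar Q}J_{\bar Q|Q}$ is a scalar, $c\bar cj=c'\bar c'j'$. Thus
$|c'/c|=q^{-\dim\n^s}$ on the imaginary axis.

For $\operatorname{Re}z>0$ the function $\bar c$ has no zeros, so a zero of $c'$
would be a zero of $c$. This is impossible, because $J_{\bar Q|Q}\ne0$ and $V_Q$
generates $i_Q\tau_z$. So the divisor of $c'/c$ is known in this half-plane, and
by reflection it is known everywhere. This gives the formula for $c'$. Comparing
absolute values on the axis gives the second equality.

\smallskip
{\sl Step 3: the position of the poles.}
It remains to prove that
\begin{equation}\label{Lfactor}
\prod_{u\in\Sigma_i}(1-uy^i)=\det(1-\gamma_z\mid\n_i^s)\qquad(i\ge1).
\end{equation}
We use induction on $|\Phi|$. For $i\ge2$ with $\n_i\neq0$, the coroots of level
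divisible by $i$ define a split group $G_{(i)}$ with fewer roots. It has $M$ as a
maximal Levi subgroup and $r_i$ as its first representation. Embed $G_{(i)}$ in a
group with connected centre and the same derived group. Since $Z(M)$ is a split
torus, this replaces $M$ by its product with a split torus. So (\ref{Lfactor})
holds for $i\ge2$ by induction. By (\ref{degree}), the two sides for $i=1$ have
the same degree. We may therefore assume that $\n_1^s\ne0$.

Let $D$ and $\hat D$ be the products over $i$ of the left and right sides of
(\ref{Lfactor}). They have the same degree in $y$ and constant term $1$. We must
show that $D=\hat D$.

The element $w$ preserves the positive roots of $\Phi_s$, and it fixes only a
line in the span of the coroots. So it permutes the simple roots of $\Phi_s$
transitively, and $\Phi_s$ has type $A_1^d$ or $A_2^d$. Let $\alpha$ be one of
these simple roots; its coroot has level $1$. Let $\nu\in\Lambda_M$ be the sum of
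the simple coroots. The longest element $w_s$ of $W_s$ represents the non-trivial
element of $N_G(M)/M$, and for $\mu\in\Lambda_M$
\begin{equation}\label{rankone}
\begin{array}{lll}
A_1^d:& w_s\mu=\mu-\alpha(\mu)\nu,& \hat D=1\pm\nu(\gamma_z),\\[2pt]
A_2^d:& w_s\mu=\mu-2\alpha(\mu)\nu,& \hat D=1-\nu(\gamma_z)^2.
\end{array}
\end{equation}
To compute $\hat D$, write $\gamma_z$ as an element of $\hat T$ times a lift of $w$
defined over $\Z$. In type $A_2^d$, if $\gamma_z^{2d}$ acts by $b$ on the simple
root vectors, then $\gamma_z^d$ acts by $-b$ on their brackets.

The zeros of $D$ are poles of $c$. So they are simple, and they satisfy
\begin{equation}\label{fixedlocus}
(w_s\mu)(\gamma_z)=\mu(\gamma_z)\quad\text{for all }\mu\in\Lambda_M.
\end{equation}
In particular $\nu(\gamma_z)^2=1$ there. This settles type $A_2^d$.

In type $A_1^d$, at a zero of $\hat D$ the element $\gamma_z$ centralizes a
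diagonal $SL_2$ in $\hat G_s$, and hence a lift of $w_s$. So the zeros of $\hat D$
also satisfy (\ref{fixedlocus}). Let $e$ be the coefficient of $\alpha_0$ in
$\alpha$. Since the centre is connected, $\alpha(\Lambda_M)=e\Z$. Since
$\alpha(\nu)=2$, we have $e\le2$. If $e=1$, then (\ref{fixedlocus}) says that
$\nu(\gamma_z)=1$, and so $D=\hat D=1-\nu(\gamma_z)$.

If $e=2$, then $|\alpha|^2=2|\alpha_0|^2$, so the simple factor containing
$\alpha_0$ has type $B$, $C$ or $F_4$. In types $C$ and $F_4$ the difference of
two orthogonal short coroots is a coroot, which forces $d=1$. Then
$\alpha^\vee=\nu$ is dominant. So $\alpha$ is the highest root and $\alpha_0$ is
the simple root not orthogonal to it. In $F_4$ that root is long, a
contradiction. Two cases remain:
\begin{itemize}
\item type $B_n$, with $Q$ the Siegel parabolic;
\item type $C_{m+1}$, with $\alpha_0=e_1-e_2$ and $\alpha=2e_1$.
\end{itemize}
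Note that (\ref{Lfactor}) is now fully proved whenever $\alpha_0$ lies in a simply
laced factor. It is then also proved in all the other cases of type $C$, because
there the relevant factor of $G_{(2)}$ is simply laced.

\smallskip
{\sl Step 4: the two classical cases.}
Let $G_0$ have connected centre, simply connected derived group, and the same
adjoint group as $G$. Then $G\times_{G_{ad}}G_0\simeq G_0\times Z(G)$ maps onto
$G$, with kernel a split torus. Both sides of (\ref{Lfactor}) are unchanged by
this pull-back and by removing direct factors. So we may take $G=GSpin_{2n+1}$
or $G=GSp_{2m+2}$.

In the first case $M=GL_n\times GL_1$, $\tau=\tau'\otimes\chi$, and $r_1$ is a
twisted symmetric square. The global argument of Step 1 gives the identity of
gamma factors corresponding to
$$L(z,\tau'\times\tau'\chi^{-1})=
L(z,\tau',\Sym^2\otimes\chi^{-1})\,L(z,\tau',\wedge^2\otimes\chi^{-1}),$$
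and (a), (b) then give this identity itself. The first and last factors come from
the simply laced groups $GL_{2n}$ and $GSpin_{2n}$, so they satisfy
(\ref{Lfactor}). Hence so does the middle one.

In the second case $M=GL_1\times GSp_{2m}$ and $\tau=\chi\otimes\tau''$, with
$\chi$ unramified. We use functoriality, in the spirit of \cite{Sa}. Let $\pi_0$
be a generic constituent of $\tau''|_{Sp_{2m}}$, and let $\varphi$ be the image in
$SO_{2m+1}$ of the parameter of $\tau''$. We must show that
$L(z,\chi\times\pi_0)=L(z,\chi\otimes\varphi)$.

By \cite[\S7, Thm.~7.3]{CKPS}, $\pi_0$ has a lift $\Pi_1\times\dots\times\Pi_r$ to
$GL_{2m+1}$ with trivial central character. Here the $\Pi_j$ are self-dual
supercuspidal representations, and
$L(z,\tau'\times\pi_0)=\prod_jL(z,\tau'\times\Pi_j)$ for every supercuspidal
$\tau'$ of a general linear group.

Since $s$ is regular in $SO_{2m+1}$, its fixed space is a line $\eta$. Its other
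eigenvalues are simple, except that $-1$ may occur twice, on two weight lines
exchanged by $w$. So the complement of $\eta$ in $\varphi$ is a sum of distinct
ramified irreducible parameters $\varphi_j$. Let $\tau_j$ be the supercuspidal
representation of a general linear group with parameter $\varphi_j$. By the cases
already proved,
$L(z,\tau_j^\vee\times\pi_0)=L(z,\varphi_j^\vee\otimes\varphi)$, and this has a
pole at $0$. Hence every $\tau_j$ occurs in the lift. Their ranks add up to $2m$,
so the one remaining factor is a character. Comparing central characters with
determinants shows that it is $\eta$. Therefore
$L(z,\chi\times\pi_0)=L(z,\chi\eta)=L(z,\chi\otimes\varphi)$.

\smallskip
{\sl Step 5: positive characteristic.}
By \cite{K} there is a local field $F'$ of characteristic $0$ with residue field
$\F_q$, and an isomorphism between the Hecke algebras of level $K_1$ over $F$ and
$F'$ that preserves $\mathsf G$ and all the $U_\lambda$. For general $\gamma$ the
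irreducible representation $i_Q\tau$ corresponds to an irreducible representation
$\pi'$ over $F'$. The level one part of a Jacquet module is described by the
action of $\mathsf M$ and of the $U_\lambda$ with $L_\lambda=M$. So $\pi'$ has
supercuspidal support $\tau(\gamma,s)$ over $F'$.

Formula (\ref{eigen}) below uses only Lemma \ref{spectral}. Applied to all
multiples of $\lambda$, it determines $c$ from the Hecke module. Hence $c$ is the
same over $F$ and $F'$. Step 2 holds in any characteristic and gives $c'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Insert Lemma \ref{spectral} into (\ref{TU}). The term indexed by $\mu$ is
conjugate under $J_{Q_\mu^-|Q}$ to the $\mathsf G$-endomorphism
$$\mu(\gamma)\,q^{-\dim N_\mu}\sum_{k\in\mathsf G/\mathsf P_{-\mu}}
k\,E_\mu J_{Q_\mu^+|Q_\mu^-}\,z_{f_\mu}\pr_\mu k^{-1}$$
of $V_{Q_\mu^-}$. Apply it to $v\in\kappa_s$ with $v(1)\neq0$, and evaluate at $1$.
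Only the trivial coset contributes, and it gives
$$\mu(\gamma)\,c(Q_\mu^+|Q_\mu^-)\,(J^0z_{f_\mu}\pr_\mu v)(1)
=\mu(\gamma)\,c(Q_\mu^+|Q_\mu^-)\,f_\mu(s)\,v(1).$$
Indeed, $z_{f_\mu}\pr_\mu v$ is fixed by $\mathsf N_\mu$, and evaluation at $1$
is $\mathsf L_\mu$-equivariant and factors through $e_{\mathsf N_{-\mu}}$. So the
eigenvalue of $T_{\lambda,f}$ is
\begin{equation}\label{eigen}
\sum_{\mu\in W\lambda\cap\Lambda_M}f_\mu(s)\,\mu(\gamma)\,c(Q_\mu^+|Q_\mu^-).
\end{equation}
By Lemma \ref{cfun} and (\ref{fixed}), this equals $a_{\lambda,f}(\gamma,s)$ for
general $\gamma$, and hence for all $\gamma$ by continuity.

Eigenvalues are multiplicative, so by Lemma \ref{closed} the linear map
$T_{\lambda,f}\mapsto a_{\lambda,f}$ is a homomorphism of algebras. It is
bijective by Proposition \ref{basis}.
\end{proof}

\section{Casselman-Shalika Formula}

\begin{Thm}\label{CS1}
Let $(\gamma,\sigma)$ be a tame parameter over an $A$-algebra $C$. There is a
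unique $C$-valued function $\cW\in(\Ind_N^G\Psi)^{I_1,\psi}$ with $\cW(1)=1$ on
which $H\simeq\cR$ acts by evaluation at $(\gamma,\sigma)$. For $x\in K$,
$$\cW(t_\lambda x)=\left\{\begin{array}{ll}
\delta_B^{1/2}(t_\lambda)\,a_{\lambda,f_{\lambda,x}}(\gamma,\sigma)
&\lambda\in\Lambda^+,\\[2pt]
0&\text{otherwise.}\end{array}\right.$$
If $C$ is an algebraically closed field, these functions are exactly the
functions $\cW_\pi$ of the irreducible generic representations of depth zero over
$C$. For $C=\C$, the function $\cW_\pi$ is obtained from the Langlands parameter
of $\pi$.
\end{Thm}

\begin{proof}
Let $u\in\Hom_K(\Gamma,\Ind_N^G\Psi)$ and $\cW=u(y_0)$. A $K_1$-fixed Whittaker
function vanishes on $Nt_\lambda K$ unless $\lambda$ is dominant. For dominant
$\lambda$ the functional $y\mapsto u(y)(t_\lambda)$ factors through
$e_\lambda\Gamma$. These functionals determine $u$, and they may be chosen
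arbitrarily.

Put $y=y_0$ in (\ref{T}). Since $\psi$ is non-degenerate,
$e_{\mathsf N_{-\lambda}}k^{-1}y_0=0$ unless $k\in N(\cO)K^\lambda$. There are
$\delta_B^{-1}(t_\lambda)$ such cosets, and they all give the same value at $1$.
Hence
$$(T_{\lambda,f}\cW)(1)=\delta_B^{-1/2}(t_\lambda)\,
u(z_f\pr_\lambda y_0)(t_\lambda).$$
It follows that $\cW\mapsto\big(h\mapsto(h\cW)(1)\big)$ is an isomorphism of
$H$-modules from $(\Ind_N^G\Psi)^{I_1,\psi}$ onto $\Hom_A(H,C)$. So every
homomorphism $H\to C$ has a unique normalized eigenfunction. Its values are given
by the last display, (\ref{fx}) and Theorem \ref{main}.

Let $C$ be an algebraically closed field. If $\pi$ is irreducible and generic of
depth zero, then $\pi^{I_1,\psi}\ne0$ by Proposition \ref{GG}, and this is a
simple $H\otimes C$-module. The algebra $\cR$ is finitely generated and
$Z_G\to\Spec\cR$ is surjective \cite{Se}. So this module is a line, and it comes
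from a parameter. Conversely, $\cW$ generates a representation of depth zero
whose $(I_1,\psi)$-eigenspace is $C\cW$. Every non-zero submodule is generic, so
it contains $\cW$ by Proposition \ref{GG}. Thus the representation is irreducible.

The last assertion follows from the first part of Theorem \ref{main}.
\end{proof}

Together with (\ref{hodge}), this proves Theorem \ref{intro:CS}. For $s=1$ the
$K$-type $\kappa_s$ is the Steinberg representation and (\ref{fixed}) is a
Hall-Littlewood polynomial, in agreement with \cite{L}.

\smallskip
The analogue of the spherical vector is the $K$-type $\kappa'_s$. Fix a cuspidal
pair $(M,s)$, a parabolic $Q$, and a non-zero $(\mathsf N,\psi)$-equivariant
functional $l$ on $V_Q$. By Proposition \ref{GG}, for every $\gamma$ it extends
uniquely to a Whittaker functional on $i_Q\tau(\gamma,s)$. Let $\cW_v$ be the
Whittaker function of $v\in V_Q$. For $\lambda$ dominant, the Iwahori
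factorization of $K_1$ gives
\begin{equation}\label{WU}
\cW_v(t_\lambda)=\delta_B^{1/2}(t_\lambda)\,l(U_\lambda v).
\end{equation}

Call a root of $\Phi_s$ positive if it occurs in $\bar Q$. Choose
$\gamma_0\in\hat Tw$ preserving a pinning of $\hat G_s$, and write
$\gamma=t\gamma_0$. The group $W_s^w$ acts on $\Lambda_M$. It is a Coxeter group
with one generator for each $w$-orbit of simple roots of $\Phi_s$. Using its sign
character, put $\alt(e^\mu)=\sum_{x\in W_s^w}\operatorname{sgn}(x)e^{x\mu}$.
Finally, define functionals on $\kappa'_s$, independent of $\gamma$, by
$$\epsilon_\mu(v)=q^{-\dim(\n_Q\cap\n_\mu)^s}\mu(\gamma_0)\;
l\left(x_\mu(J^0_{Q_\mu^-|Q})^{-1}E_\mu J^0_{Q_\mu^+|Q_\mu^-}
J^0_{Q_\mu^-|Q}\,x_\mu^{-1}v\right).$$

\begin{Thm}\label{CS2}
For $v\in\kappa'_s$ and $\lambda\in\Lambda^+$,
$$\cW_v(t_\lambda)=\delta_B^{1/2}(t_\lambda)\det(1-q^{-1}\gamma\mid\n_Q^s)
\sum_\mu\epsilon_\mu(v)\,\frac{\alt(e^\mu)(t)}{\det(1-\gamma\mid\n_Q^s)},$$
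where $\mu$ runs over the elements of $W\lambda\cap\Lambda_M$ that are strictly
dominant for $\Phi_s$.
\end{Thm}

Let $\rho_s$ be half the sum of the positive coroots of $\Phi_s$. By Jantzen's
twisted character formula \cite{J}, the last fraction is
$\rho_s(t)\tr(\gamma\mid V_{\mu-\rho_s})$. Here $V_{\mu-\rho_s}$ is the
irreducible representation of $\hat G_s$, or of a double cover, with highest
weight $\mu-\rho_s$, and $\gamma_0$ acts on it fixing the highest weight vector.
For $s=1$ and $Q=\bar B$ the only possible term is $\mu=\lambda$, the functional
$\epsilon_\lambda$ does not depend on $\lambda$, and we recover the formula of
\cite{CS} in the form given in \cite{G}.

\begin{proof}
Insert Lemma \ref{spectral} into (\ref{WU}). The functional $l$ factors through
$\kappa_s$. So the term indexed by $\mu$ is
$$\mu(t)\,\epsilon_\mu(v)\cdot q^{\dim(\n_Q\cap\n_\mu)^s}\,
\frac{c'(Q_\mu^+|Q_\mu^-)\,c'(Q_\mu^-|Q)}{c(Q_\mu^-|Q)}.$$
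By \ref{sec:finite}(2), $E_\mu$ maps $\kappa'_s$ into the representation induced
from its analogue for $L_\mu$. This contains $\kappa_s$ only if
$\Phi_s\cap\Phi_{L_\mu}=\emptyset$, so otherwise $\epsilon_\mu=0$. For the
remaining $\mu$, use Lemma \ref{cfun} and the identity
$$q\cdot\frac{1-q^{-1}Y^{-1}}{1-Y^{-1}}\cdot\frac{1-q^{-1}Y}{1-qY}
=\frac{1-q^{-1}Y}{1-Y}.$$
We obtain
$$l(U_\lambda v)=\frac{\det(1-q^{-1}\gamma\mid\n_Q^s)}{\det(1-\gamma\mid\n_Q^s)}
\sum_{\mu\in W\lambda\cap\Lambda_M}\epsilon_\mu(v)\,\mu(t).$$

The left side is a Laurent polynomial in $t$. Take a $w$-orbit of simple roots of
$\Phi_s$, with Coxeter generator $x$. Let $\beta$ be the sum of its coroots in type
$A_1^d$, and twice that sum in type $A_2^d$. As in (\ref{rankone}), we have
$x\mu\in\mu+\Z\beta$, and $1-\beta(t)^{-1}$ divides the denominator because
$\gamma_0$ is pinned. This factor is prime to the numerator, which has no zeros
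with $t$ unitary. So it divides the sum. In other words, the coefficients of the
sum add up to zero on each coset $\mu+\Z\beta$. The only elements of norm
$|\lambda|$ in that coset are $\mu$ and $x\mu$. Hence
$\epsilon_{x\mu}=-\epsilon_\mu$, and the theorem follows.
\end{proof}

\end{document}
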